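\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\YY}{\mathbb Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dR}{\operatorname{dR}}
\newcommand{\RG}{\mathbf R\Gamma_{\mathrm{an}}}
\newcommand{\Han}{H_{\mathrm{an}}}

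\title[Analytic cohomology over close fields and function fields]
{Analytic $(\varphi,\Gamma)$-modules over close local fields and over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a close fields theorem for $p$-adic Galois representations with infinite ramification. If a uniformiser of $L'$ is close to the $p^a$-th power of a uniformiser of $L$, then the $L'$-analytic $(\varphi,\Gamma)$-modules of bounded level embed into the $L$-analytic ones, compatibly with analytic cohomology and with \'etaleness. In the limit we obtain a $p$-adic Hodge theory for $\FF_q((z))$ with coefficients of characteristic zero. Its cohomology is perfect in affinoid families and has Euler characteristic minus the rank, and its \'etale objects form a full subcategory of the $\Cp$-linear Galois representations. For embeddings coming from a Kummer tower we show that weakly admissible filtered $\varphi$-modules with weights in $\ZZ[1/p]$ give such representations.
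\end{abstract}
\maketitle

\section*{Introduction}
Let $L/\QQ_p$ be a finite extension with residue field $\FF_q$. By a theorem of Berger \cite{Ber16}, the $L$-analytic representations of $G_L$ are the same as the \'etale $L$-analytic Lubin-Tate $(\varphi_L,\Gamma_L)$-modules over the Robba ring. Steingart \cite{Ste} proved that the analytic cohomology of an affinoid family of $L$-analytic modules is a perfect complex. Its Euler characteristic is now known to be minus the rank (cf.\ \cite{SS}). For Galois cohomology the answer is $[L:\QQ_p]$ times as large. Analytic cohomology thus does not see the degree of $L$, and one may ask how much of $L$ the analytic theory sees at all. In particular, does it survive when $L$ becomes more and more ramified and degenerates to $F=\FF_q((z))$?

For representations of bounded ramification this is answered by the theory of close fields of Krasner and Deligne \cite{Del}. Li-Huerta \cite{LH} has extended that theory to the geometry of the Fargues-Fontaine curve with $\ell$-adic coefficients. Neither applies to a representation with a non-zero Sen weight, since no ramification subgroup acts trivially on it. The function field side has its own difficulty. Already $H^1(G_F,\QQ_p)$ is infinite dimensional, and the classical overconvergence condition leaves only the representations with finite inertia \cite{Tsu}. The analogues of Fontaine's theory for $F$ in \cite{GL,Har} have coefficients of characteristic $p$.

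We show that both the comparison of close fields and the passage to $F$ can be carried out in characteristic zero. The role of the ramification bound is played by the \emph{level} of a module (Definition \ref{def:level}), which bounds the radius of overconvergence and the radius of analyticity at once. Every affinoid family has finite level. Crystalline modules have level $2$, and in any family the fibres near a crystalline one have level $7$ (Proposition \ref{prop:open}). Let $K\subset\Cp$ be a complete field and let $A$ be $K$-affinoid.

\begin{introtheorem}[Theorems \ref{thm:close} and \ref{thm:etale}]
Let $L,L'\subset K$ be finite extensions of $\QQ_p$ with residue field $\FF_q$ and uniformisers $\pi,\pi'$. Suppose that $|\pi^P-\pi'|\le|\pi'|^N$, where $P\geq1$ is a power of $p$ and $N\le e(L'/\QQ_p)$. For $2\le m\le N-7$ there is an exact, fully faithful tensor functor $\theta^*$ from $L'$-analytic to $L$-analytic $(\varphi,\Gamma)$-modules of level $m$ over $\cR_A$, with the following properties.
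\begin{enumerate}[1.)]
\item It is an equivalence if $P=1$. In general it is essentially surjective up to modifications at the zeros of the Lubin-Tate logarithm.
\item It multiplies Sen operators by $P$, and $\RG(\theta^*M)\simeq\RG(M)$.
\item If $A=K$ is finite over $\QQ_p$, it sends analytic representations of $G_{L'}$ to analytic representations of $G_L$ with the same algebraic monodromy group over $\overline K$.
\end{enumerate}
\end{introtheorem}

One may take $L=L'(\pi'^{1/P})$ and $N=e(L'/\QQ_p)$. Then $\theta^*$ is a base change functor inside the analytic categories, which restriction to $G_L$ is not. Iterating it leads to the function field, in the spirit of the field of norms \cite{Win}. Fix an embedding $F\to\Cp^\flat$, $z\mapsto\zeta$. The elements $\pi_i=(\zeta^{1/p^i})^\sharp$ need not be algebraic. Nevertheless there is a Lubin-Tate theory for $\pi_i$ up to a level which tends to infinity with $i$. We define the category $\Mod_F(A)$ of \emph{analytic $(\varphi,\Gamma)$-modules for $F$} as the union of the resulting categories.

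\begin{introtheorem}[Theorem \ref{thm:Ffinite}]
Let $A$ be $\Cp$-affinoid and let $M\in\Mod_F(A)$. Then $\RG(M)\in\mathbf D^{[0,2]}_{\mathrm{perf}}(A)$, its formation commutes with every affinoid base change, and its Euler characteristic is $-\rank M$.
\end{introtheorem}

\begin{introtheorem}[Theorem \ref{thm:galois}, Proposition \ref{prop:artin}, Theorem \ref{thm:CF}]
There is an exact, fully faithful tensor functor $V$ from the \'etale objects of $\Mod_F(\Cp)$ to the continuous $\Cp$-linear representations of $G_F$. Moreover:
\begin{enumerate}[1.)]
\item $\Han^1(M)$ is a finite dimensional subspace of $H^1(G_F,V(M))$.
\item The image of $V$ contains all representations with finite image, and the lift $\chi^\sharp\colon G_F\to o_F^\times\to\Cp^\times$ of the Carlitz character.
\item Suppose that $\zeta^\sharp$ is a uniformiser of a $p$-adic field $L$ with residue field $\FF_q$. Then every weakly admissible filtered $\varphi$-module $\cD$ over $\bigcup_iL(\pi_i)$, with jumps in $\ZZ[1/p]$, defines a representation $V(\cD)$ of $G_F$ of the same dimension. One has $\Hom_{G_F}(V(\cD),V(\cD'))=\Cp\otimes\Hom(\cD,\cD')$.
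\end{enumerate}
\end{introtheorem}

Part 3.) is not the restriction of crystalline representations to a Kummer tower studied in \cite{Kis}. The character $\chi^\sharp$ is one of the $V(\cD)$, and its image is not a $p$-adic Lie group.

The proofs rest on two observations. First, the Lubin-Tate logarithm is an isometry on small discs. Hence congruences between Frobenius polynomials can be corrected to exact identities on a large closed disc. Second, translation by a $\pi$-torsion point is joined to the identity by a disc of translations. This localises the cohomology of the kernel of $\psi$ at the zeros of the logarithm. It replaces \cite[Theorem 1]{Ste}, which needs a period of the Lubin-Tate group and radii tending to $1$. Neither is available to us.

Viewing a $(\varphi,\Gamma)$-module as a logarithmic connection goes back to Berger \cite{Ber02}; see \cite{ALRS} for a geometric account. Lie algebra versions of the Herr complex appear in \cite{FX}, and the vanishing on the kernel of $\psi$ for $p$-adic fields appears in \cite{BF}. We pass from vanishing to finiteness as in \cite{Bel,Ste}. Computing an Euler characteristic from a very ramified twist is in the spirit of the stationary phase arguments of Deligne and Laumon.

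We point out the limits of our results. The closeness in Theorem 1 is measured inside $\Cp$, which is stronger than Deligne's condition. The category $\Mod_F$ is attached to the pair $(z,\zeta)$. Finally, we do not prove that every \'etale $L$-analytic module remains \'etale for $F$. We prove it for crystalline modules and their neighbours.

\section{Preliminaries}
Throughout, $K\subset\Cp$ is a complete field containing $\ZZ_q=W(\FF_q)$, and $\BB$ is the closed unit disc. We put $\mu=\mu_{q-1}\cup\{0\}$. Statements which can be checked after a finite extension of $K$ will be checked there without comment.

\subsection{Truncated Lubin-Tate groups}
\begin{defn}
Let $N\ge2$. An element $\pi\in K$ with $0<|\pi|<1$ has \textbf{precision $N$} if $|p|\le|\pi|^N$. If $\pi$ is a uniformiser of a finite extension $L\subset K$ of $\QQ_p$ with residue field $\FF_q$, we also allow $N=\infty$.
\end{defn}

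Fix such a $\pi$. Put $f(T)=\pi T+T^q$ and $r_n=|\pi|^{q^{1-n}/(q-1)}$, so that $r_0=|\pi|r_1$. Let $D_n=\{|T|\le r_n\}$. For integers $1\le a\le b$ let $Y_{[a,b]}=\{r_a\le|T|\le r_b\}$ and $Y_a=Y_{[a,a]}$. The map $f$ is finite \'etale of degree $q$ on the open unit disc, with $f^{-1}(D_n)=D_{n+1}$ and $f^{-1}(Y_I)=Y_{I+1}$. Its iterates satisfy
\begin{equation}\label{eq:iterate}
|f^j|\le|\pi|^{j-n}r_0\quad\text{on }D_n\quad\text{for all }j\ge0.
\end{equation}
Hence $t=\lim\pi^{-j}f^j$ converges on the open unit disc, and $t\circ f=\pi t$.

\begin{lem}\label{lem:shadow}
\begin{enumerate}[(i)]
\item The function $t$ is an isometry on every open disc of radius $r_1$. The map $t\colon D_n\to\pi^{-n}D_0$ is finite \'etale of degree $q^n$.
\item Let $R$ be a reduced affinoid or a perfectoid $K$-algebra with its spectral norm. Let $x_0,x_1,\dots\in R$ satisfy
$$|x_0|\le r_n,\qquad|x_{j+1}-f(x_j)|\le|\pi|^{j+1}r_0,\qquad\pi^{-j}x_j\to y.$$
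Then there is a unique $x\in R$ with $|x-x_0|\le r_0$ and $t(x)=y$.
\end{enumerate}
\end{lem}
\begin{proof}
For $|x|<1$ and $|h|<r_1$ the binomial formula gives $|f(x+h)-f(x)|=|\pi h|$. Iterating, $|t(x+h)-t(x)|=|h|$. In particular $t$ is an automorphism of $D_0$, and (i) follows from $t=\pi^{-n}t\circ f^n$.

By (i), consecutive terms of the sequence $\pi^{-j}t(x_j)$ differ by at most $r_0$. Its limit is $y$, because $t(T)=T+O(T^2)$. So $|y-t(x_0)|\le r_0$. Again by (i), the map $h\mapsto t(x_0+h)-t(x_0)$ is an automorphism of the disc of radius $r_0$ over $R$.
\end{proof}

Since $t$ is \'etale and separated, we have the following \emph{uniqueness principle}. Two maps from a connected space to $D_n$ are equal if they have the same composite with $t$ and agree at one point. We write $t^{-1}(\cdot)$ for the inverse of $t$ on $D_0$.

For $1\le n\le N$ define the affinoid subspace
$$O_n=\coprod_{a_0,\dots,a_{n-1}\in\mu}\Big(\sum a_j\pi^j+\pi^n\BB\Big)\subset\mathbb A^1.$$
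It is a subring, since its points are $\ZZ_q[\pi]+\pi^no_{\Cp}$. Let $U_n$ be its unit group and $H_n=1+\pi^n\BB$ the identity component of $U_n$. Put $\Gamma=U_N(K)$ if $N<\infty$ and $\Gamma=o_L^\times$ if $N=\infty$. With $\Gamma_n=\Gamma\cap H_n$ we have $\Gamma/\Gamma_n=U_n/H_n$.

\begin{prop}\label{prop:LT}
For $1\le n<N$ there is a unique $O_n$-module structure $(\oplus,[a])$ on $D_n$, with origin $0$, for which $t$ is $O_n$-linear. These structures are compatible as $n$ varies, and $[\pi]=f$. If $N<\infty$, then
\begin{equation}\label{eq:digits}
\Big|[a]x-\sum a_jx^{q^j}\Big|\le|\pi|\qquad\text{for }a\in\sum a_j\pi^j+\pi^n\BB.
\end{equation}
\end{prop}
\begin{proof}
If $N=\infty$, let $\oplus$ be the Lubin-Tate group law of $f$. Otherwise apply Lemma \ref{lem:shadow}(ii) to $x_j=f^j(x)+f^j(y)$ on $D_n\times D_n$. By \eqref{eq:iterate} the error at step $j$ is at most $|p||\pi|^{j-n}r_0\le|\pi|^{j+1}r_0$. We obtain $x\oplus y$, within $r_0$ of $x+y$, with $t(x\oplus y)=t(x)+t(y)$. For $a=\sum a_j\pi^j+\pi^nb$ put
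$$[a]x=a_0x\oplus a_1f(x)\oplus\dots\oplus a_{n-1}f^{n-1}(x)\oplus t^{-1}(b\pi^nt(x)).$$
Then $t([a]x)=at(x)$, and \eqref{eq:digits} holds if $N<\infty$. All remaining assertions are identities which hold after composing with $t$ and at the origin. They follow from the uniqueness principle.
\end{proof}

Translations and units act as automorphisms of a disc, hence as isometries. The kernel $\Lambda_n$ of $t$ on $D_n$ is the kernel of $f^n$ and has order $q^n$. It is free of rank one over $O_n/\pi^n\BB$, generated by any of its elements on $Y_n$. Thus $\Gamma/\Gamma_n$ acts simply transitively on the zeros of $t$ on $Y_n$. The covering $f\colon D_n\to D_{n-1}$ is Galois with group $\Lambda_1$.

\subsection{$(\varphi,\Gamma)$-modules of finite level}
Let $A$ be $K$-affinoid. Vector bundles live on products with $\operatorname{Sp}A$, which we omit from the notation. Equivariance under a rigid group is meant in the rigid analytic sense.

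\begin{defn}\label{def:level}
Let $2\le m<N$. A \textbf{$(\varphi,\Gamma)$-module of level $m$} is a $U_m$-equivariant vector bundle $M$ on $Y_{[m-1,m]}$ with an equivariant isomorphism $f^*(M|_{Y_{m-1}})\cong M|_{Y_m}$. We denote their category by $\Mod_m(\pi,A)$.
\end{defn}

Gluing the bundles $(f^k)^*M$ extends $M$ to all $Y_I$ with $I\subset[m-1,\infty)$. We write $M_I$ for the sections over $Y_I$, and $\varphi\colon M_I\to M_{I+1}$ for the Frobenius. If $I\subset[m-1,n]$ with $m\le n<N$, then $U_n$ acts on $M_I$. Let $\nabla$ be the derivative of the action of $H_n$. It commutes with $\varphi$ and $\Gamma$, and on functions it is $t\,d/dt$. The \textbf{Sen operator} is the action of $\nabla$ on the fibre at a zero of $t$.

\begin{lem}\label{lem:levels}
\begin{enumerate}[(i)]
\item If $m+1<N$, the functor $\Mod_m(\pi,A)\to\Mod_{m+1}(\pi,A)$ is fully faithful, and its image is closed under stable subbundles.
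\item If $N=\infty$, the union of the $\Mod_m(\pi,A)$ is the category of $L$-analytic $(\varphi_L,\Gamma_L)$-modules over the relative Robba ring $\cR_A$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The group $\Lambda_1$ acts on $M_{[m,m+1]}=f^*M_{[m-1,m]}$. A morphism or subbundle compatible with $\varphi$ is $\Lambda_1$-invariant on the circle $Y_{m+1}$. Restriction to this circle is injective, so it is invariant on $Y_{[m,m+1]}$ and descends to $Y_{[m-1,m]}$. Compatibility with $\varphi$ can be checked after applying $f^*$. Equivariance passes from $U_{m+1}$ to $U_m$, since $U_{m+1}$ contains an open subset of each component of $U_m$.

(ii) Modules of finite level are $L$-analytic. Conversely, take a model of an $L$-analytic module and $k$ large. For some $j\ge k$, the orbit maps of finitely many generators of $M_{[k-1,k]}$ are given on $\Gamma_j$ by power series converging on $H_j$. As $\Gamma_j$ is Zariski dense in $H_j$, these series define an action of $U_j=\Gamma H_j$. The pullback along $f^{j-k}$ has level $j$.
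\end{proof}

\section{Localisation on the kernel of $\psi$}
Let $M\in\Mod_m(\pi,A)$. For an affinoid $R\subset Y_I$ put $\dR(R)=[M(R)\xrightarrow{\nabla}M(R)]$, in degrees $0$ and $1$. Suppose that $I\subset[m,N-1]$ and that $R$ is $\Lambda_1$-stable. Then $\Lambda_1$ acts on $\dR(R)$. We let $\dR(R)^{\psi=0}$ be the kernel of the sum over $\Lambda_1$, which is a direct summand. In particular $M_I=\varphi(M_{I-1})\oplus M_I^{\psi=0}$.

\subsection{Homotopies}
Let $s\mapsto\tau_s$ be an analytic family of operators on a Banach module, parametrised by a closed disc, with $\tau_{s_0}=1$. Suppose that $\partial$ commutes with the $\tau_s$ and that $\frac d{ds}\tau_s=w(s)\tau_s\partial$ for an analytic function $w$. If $u$ lies in a strictly smaller disc around $s_0$, termwise integration gives
\begin{equation}\label{eq:homotopy}
\tau_u-1=\partial J=J\partial,\qquad J=\int_{s_0}^uw(s)\tau_s\,ds.
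\end{equation}
Applied to $H_n$, this shows that each element of $\Gamma_{n+1}$ is homotopic to the identity on $\dR(Y_I)$ for $I\subset[m-1,n]$. The homotopy commutes with $\varphi$, with $\Gamma$ and with restrictions.

\subsection{Localisation at the zeros of $t$}
Put $\kappa=m+2$. For $\kappa<l<N$ let
$$S_l=\{y\in Y_l:|t(y)|\le|\pi|^{-\kappa}r_0\}=\bigcup_v(v\oplus D_\kappa),$$
where $v$ runs over the zeros of $t$ on $Y_l$. For $I\subset[\kappa+1,N-1]$, the locus $|t|\le|\pi|^{-\kappa}r_0$ in $Y_I$ is the union of the $S_l$ with $l\in I\cap\ZZ$.

\begin{prop}\label{prop:local}
\begin{enumerate}[(i)]
\item For $I\subset[\kappa+1,N-1]$, the restriction
$$\dR(Y_I)^{\psi=0}\to\bigoplus_{l\in I\cap\ZZ}\dR(S_l)^{\psi=0}$$
is a quasi-isomorphism.
\item Let $m+4\le l<N$. On the cohomology of $\dR(S_l)^{\psi=0}$ the group $\Gamma_l$ acts trivially, and $\Gamma_{l-1}$ has no non-zero invariants.
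\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $R\subset Y_I\cap Y_{[m+k-1,m+k]}$, with $m+k<N$, be an affinoid stable under translation by $D_2$, on which $|t|\ge|\pi|^{-\kappa}r_0$. By Mayer-Vietoris it suffices to show that $\dR(R)^{\psi=0}$ is acyclic for all such $R$.

For $s\in D_2$ and $y\in R$, the element $a=1+t(s)/t(y)$ lies in $H_m$. The uniqueness principle gives
$$f^k(y\oplus s)=[a]f^k(y).$$
The $H_m$-equivariance of $M$ on $Y_{[m-1,m]}$ therefore lifts translation by $s$ to an operator $\tau_s$ on $M(R)$, analytic in $s$. For $s\in\Lambda_1$ we have $a=1$, so $\tau_s$ is the given action of $\Lambda_1$. Put $\partial=\frac1t\nabla$. The chain rule gives
$$\frac d{ds}\tau_s=\frac{dt}{dT}(s)\,\tau_s\partial,\qquad\partial\tau_s=\tau_s\partial.$$
Since $\Lambda_1\subset D_1$, formula \eqref{eq:homotopy} shows that $\Lambda_1$ acts trivially on the kernel and cokernel of $\partial$. The same holds for $\nabla$, because $t$ is a $\Lambda_1$-invariant unit on $R$.

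(ii) For $a\in H_\kappa$ and $y\in S_l$ put $\sigma_a(y)=y\oplus t^{-1}((a-1)t(y))$. We have $f^{l-m}\sigma_a=[a]f^{l-m}$. Hence the $\sigma_a$ define an action of $H_\kappa$ on $M(S_l)$, with derivative $\nabla$. By \eqref{eq:homotopy}, $\sigma_\gamma$ is trivial on cohomology for $\gamma\in\Gamma_{l-1}\subset H_{\kappa+1}$. On the disc $v\oplus D_\kappa$ we have
$$[\gamma]y=\sigma_\gamma(y)\oplus[\gamma-1]v,\qquad[\gamma-1]v\in\Lambda_1.$$
The lifts of both sides to $M$ agree, as both are pulled back from the action of $\gamma$ on $M|_{Y_m}$. So $\gamma$ acts on the cohomology of this disc as $[\gamma-1]v$ does. The claim follows, because $\gamma\mapsto[\gamma-1]v$ is a bijection $\Gamma_{l-1}/\Gamma_l\to\Lambda_1$.
\end{proof}

\section{Analytic cohomology via truncated Herr complexes}
In this section $M\in\Mod_m(\pi,A)$ and $N\ge m+7$.

\subsection{Finiteness and base change}
For integers $m-1\le a<b<N$ let $C_{[a,b]}$ be the total complex of
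$$\varphi-1\colon\dR(Y_{[a,b]})\to\dR(Y_{[a+1,b]}).$$
In $\mathbf D(A)$ it carries an action of the finite group $\Gamma/\Gamma_{b+1}$.

\begin{lem}\label{lem:stable}
\begin{enumerate}[(i)]
\item For $b\le b'<N$, the restriction $C_{[a,b']}\to C_{[a,b]}$ is a quasi-isomorphism.
\item For $m+3\le a<N-2$, the map $\varphi\colon C_{[a,a+1]}\to C_{[a+1,a+2]}$ is injective, and its cokernel is quasi-isomorphic to $\dR(S_{a+1})^{\psi=0}$. In particular $\varphi$ is an isomorphism on the $\Gamma$-invariants of the cohomology.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We may assume $b'=b+1$ and omit $\nabla$. The cone then has the form
$$M_{[a,b+1]}\to M_{[a,b]}\oplus M_{[a+1,b+1]}\to M_{[a+1,b]}.$$
The automorphism $(v,w)\mapsto(v,\varphi v-w)$ of the middle term turns it into a Mayer-Vietoris sequence, which is short exact.

(ii) Up to sign, the cokernel is the total complex of the restriction $\dR(Y_{[a+1,a+2]})^{\psi=0}\to\dR(Y_{a+2})^{\psi=0}$. Now apply Proposition \ref{prop:local}.
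\end{proof}

\begin{defn}
We let $\RG(M)$ be the direct summand of $C_{[m+3,m+4]}$ in $\mathbf D(A)$ on which $\Gamma$ acts trivially. Its cohomology groups are denoted by $\Han^i(M)$.
\end{defn}

By Lemma \ref{lem:stable}, any $C_{[a,b]}$ with $a\ge m+3$ gives the same result. In particular $\RG(M)$ does not change when the level is raised.

\begin{rem}
For $N=\infty$ these groups are the $\Gamma$-invariants of the $(\varphi,\nabla)$-cohomology over $\cR_A$; for the limit over $b$ see \cite[Section 3.3]{Ste}. This is the usual analytic cohomology. Indeed, in the notation of \cite{Ste} one has $\nabla=ZQ(Z)$ with $Q(0)\neq0$, so the $(\varphi,Z)$-complex is the direct summand of the $(\varphi,\nabla)$-complex on which $Z$ acts by zero. A uniformiser also has every precision $2\le N\le e(L/\QQ_p)$. For $m\le N-7$, the category $\Mod_m$ and the functor $\RG$ are the same for $N$ as for $\infty$.
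\end{rem}

\begin{thm}\label{thm:perfect}
We have $\RG(M)\in\mathbf D^{[0,2]}_{\mathrm{perf}}(A)$. For every morphism $A\to A'$ of affinoid algebras, $\RG(M)\otimes^{\mathbb L}_AA'\simeq\RG(M\hat\otimes_AA')$.
\end{thm}
\begin{proof}
We use \cite[Lemma 1.10]{KL} in the following form. If a quasi-isomorphism of bounded complexes of Banach $A$-modules is completely continuous in each degree, then their cohomology is finitely generated.

Let $a=m+3$. The restriction $C_{[a,a+3]}\to C_{[a+1,a+2]}$ is completely continuous and homotopic to $\varphi$. By Lemma \ref{lem:stable} it is an isomorphism on the $\Gamma$-invariants of the cohomology. Let $E$ be the average of a set of representatives of $\Gamma/\Gamma_{m+7}$. For either complex $C$, let $C^\natural$ be the mapping fibre of $E-1$ on $C$. There are natural exact sequences
\begin{equation}\label{eq:natural}
0\to H^{i-1}(C)^\Gamma\to H^i(C^\natural)\to H^i(C)^\Gamma\to0.
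\end{equation}
So the restriction is a completely continuous quasi-isomorphism on the $C^\natural$, and the $\Han^i(M)$ are finitely generated. The terms of $C$ are direct summands of orthonormalisable $A$-modules, hence flat. Thus $\RG(M)$ is perfect of amplitude $[0,2]$, and $C^\natural$ is perfect.

Choose a quasi-isomorphism from a bounded complex of finite projective modules to $C^\natural$. Its cone is a bounded exact complex of projective Banach modules, so it is split exact. It therefore stays exact after applying $\hat\otimes_AA'$. Hence $C^\natural\otimes_AA'\to C^\natural\hat\otimes_AA'$ is a quasi-isomorphism. Base change follows from \eqref{eq:natural} by induction on $i$.
\end{proof}

\subsection{The Euler-Poincar\'e formula}
Here $A=K=\Cp$. Put $\omega=|p|^{1/(p-1)}$. The logarithm maps $H_n$ onto a closed disc, of radius $\ell_n$ say. It is a finite Galois covering with group $H_n\cap\mu_{p^\infty}$. Hence every analytic character of $H_n$ has the form
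\begin{equation}\label{eq:characters}
h\mapsto h^j\exp(\nu\log h),\qquad j\in\ZZ_{\ge0},\quad|\nu|\ell_n<\omega.
\end{equation}
A character of $\Gamma/\Gamma_l$ has \emph{conductor $l$} if it is non-trivial on $\Gamma_{l-1}$.

\begin{lem}\label{lem:index}
Let $2m+6\le l<N$ and let $\delta$ have conductor $l$. The $\delta$-part of the cohomology of $\dR(S_l)^{\psi=0}$ is finite dimensional, with Euler characteristic $-\rank M$.
\end{lem}
\begin{proof}
Define $S_l^+\supset S_l$ using $\kappa+1$ instead of $\kappa$. The image $Z=f^{l-m}(S_l^+)$ is a disjoint union of discs of radius less than $r_0$, one around each zero of $t$ on $Y_m$. Thus $Z=U_m\times^{H_m}Z_0$, where $Z_0$ is a disc with coordinate $t$ on which $H_m$ acts by multiplication.

Let $\cN$ be any $H_m$-equivariant bundle on $Z_0$, possibly with affinoid coefficients. Induce it to $Z$ and pull it back to $S_l^+$. The proof of Proposition \ref{prop:local} applies to the result. In particular the completely continuous map
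\begin{equation}\label{eq:plus}
\dR(S_l^+)^{\psi=0}\to\dR(S_l)^{\psi=0}
\end{equation}
is a quasi-isomorphism. As in Theorem \ref{thm:perfect}, the $\delta$-part is perfect and commutes with base change. Its Euler characteristic $\chi_\delta(\cN)$ is therefore additive, and constant in connected families. We claim that it equals $-\rank\cN$.

Pulling back along $t\mapsto\alpha t$, for $\alpha\in\BB$, deforms $\cN$ to a constant bundle attached to a representation of $H_m$. By additivity we may take this representation to be a character \eqref{eq:characters}. Scaling $\nu$ deforms it to $h^j$, that is, to $\cN=t^j\cO$. The complex attached to $\cO/t^j$ has two equal finite dimensional terms, so $\chi_\delta(t^j\cO)=\chi_\delta(\cO)$.

Finally let $\cN=\cO$. The kernel of $\nabla$ consists of the locally constant functions, and these are $\Lambda_1$-invariant. The image of $\nabla$ lies in $t\cO$. Conversely, an element of $t\cO(S_l^+)$ lies in the image of $\nabla$ after restriction to $S_l$, by integration. As \eqref{eq:plus} is a quasi-isomorphism, $H^1$ is therefore $(\cO(S_l)/t)^{\psi=0}$. Now $\cO(S_l)/t$ is the regular representation of $\Gamma/\Gamma_l$, and its $\Lambda_1$-invariants are its $\Gamma_{l-1}$-invariants. So $\delta$ occurs exactly once in $H^1$.
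\end{proof}

\begin{lem}\label{lem:connect}
Let $3\le l_0<N$. For some $l\in\{l_0,l_0+1\}$ there is a family of characters of $U_l$ over a connected affinoid which contains both the trivial character and a finite order character of conductor $l$.
\end{lem}
\begin{proof}
Put $g=1+\pi^{l-1}$. If $|\log g|\le\ell_l$, then $g\in\xi H_l$ for some $\xi\in\mu_{p^\infty}$, and $|\xi-1|=|\pi|^{l-1}$. The valuations of the elements $\xi-1$ differ by powers of $p$, so this cannot happen for both values of $l$. Choose $l$ with $|\log g|>\ell_l$, and choose $\varepsilon\in|\Cp^\times|$ with $\omega/|\log g|<\varepsilon<\omega/\ell_l$.

The characters of $U_l$ which restrict to $\exp(\nu\log h)$ on $H_l$ form a finite \'etale Galois covering of the disc $|\nu|\le\varepsilon$. Let $\mathcal W$ be the component of the trivial character. Its Galois group is its fibre over $\nu=0$, which is a group of characters of $U_l/H_l$. If all of these were trivial on $g$, evaluation at $g$ would descend to a function on the disc. The Taylor series of this function would be $\exp(\nu\log g)$, which does not converge on the disc. So $\mathcal W$ contains a character of conductor $l$.
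\end{proof}

\begin{thm}\label{thm:euler}
If $N\ge2m+14$, then $\sum_i(-1)^i\dim\Han^i(M)=-\rank M$.
\end{thm}
\begin{proof}
Take $l_0=2m+6$ in Lemma \ref{lem:connect}. Twisting the action of $U_l$ on $M$ by the family gives a module of level $l$ over $\mathcal W$. By Theorem \ref{thm:perfect} it suffices to treat the twist of $M$ by a character $\delta^{-1}$ of conductor $l$. The cohomology of this twist is the $\delta$-part of the cohomology of $C_{[l+3,l+4]}$.

The $\delta$-part of $C_{[m+3,m+4]}$ vanishes, because $\Gamma_{m+5}$ acts trivially. By Lemma \ref{lem:stable}(ii), the two complexes differ by the $\dR(S_j)^{\psi=0}$ with $m+4\le j\le l+3$. By Proposition \ref{prop:local}(ii), only $j=l$ contributes to the $\delta$-part. Conclude by Lemma \ref{lem:index}.
\end{proof}

\subsection{The level in families}
The next result shows that bounding the level leaves open subsets of moduli. Its proof is the usual Tate-Sen iteration, with Proposition \ref{prop:local} as input.

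\begin{prop}\label{prop:open}
Let $\mathcal M$ be a module of level $l\ge m+5$ over $A$. Suppose that its fibre $\mathcal M_x$ at a $K$-point $x$ has level $m$. Then $\mathcal M$ has level $m+5$ over an affinoid neighbourhood of $x$.
\end{prop}
\begin{proof}
Let $\gamma_1,\dots,\gamma_r\in\Gamma$ generate $\Gamma/\Gamma_{l+1}$. For $I\subset[m+4,l]$, the Koszul complex of $\nabla,\gamma_1-1,\dots,\gamma_r-1$ on $\operatorname{End}(\mathcal M_x)_I^{\psi=0}$ is acyclic by Proposition \ref{prop:local}. Its terms are Banach spaces of countable type, so its differential $d$ has a bounded contraction $h$. We write $\beta^\psi$ for the $\psi=0$ component of $\beta$.

Suppose that $\mathcal M$, with $\varphi$, $\nabla$ and the $\gamma_i$, is defined on $Y_{[a,a+1]}$, where $m+4\le a<l$. After shrinking $A$ we identify the bundle with $\mathcal M_x\hat\otimes A$. The operators become $\nabla+\epsilon_0$ and $(1+\epsilon_i)\gamma_i$. Here the $1$-cochain $\epsilon$ vanishes at $x$, so it may be assumed as small as we like. Since the operators commute, $\|d\epsilon^\psi\|=O(\|\epsilon\|\|\epsilon^\psi\|)$. The change of basis $1-h\epsilon^\psi$ changes $\epsilon$ by $O(\|\epsilon^\psi\|)$ and replaces $\epsilon^\psi$ by a term of size $O(\|\epsilon\|\|\epsilon^\psi\|)$. Iterating, we reach $\epsilon^\psi=0$. So the bundle and its operators descend to $Y_{[a-1,a]}$.

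The Frobenius structure on $Y_{a+1}$ is now given by some $1+\beta$ which intertwines two $\Lambda_1$-invariant systems of operators. Hence $\|d\beta^\psi\|=O(\|\epsilon\|\|\beta^\psi\|)$, with $\epsilon$ the initial cochain. This forces $\beta^\psi=0$, so the Frobenius structure descends too.

By induction we arrive at $Y_{[m+3,m+4]}$, where $H_{m+4}$ acts on $\mathcal M_x$. Integrating $\nabla+\epsilon_0$ amounts to solving a linear differential equation on $H_{m+4}$ with coefficients of size $O(\|\epsilon_0\|)$. For small $\epsilon_0$ the solution converges on $H_{m+5}$. It gives an action of $H_{m+5}$ which commutes with $\varphi$ and the $\gamma_i$ and induces the original action of $H_l$. On $\Gamma_{m+5}$ it differs from the action of $\Gamma$ by a representation of the finite group $\Gamma_{m+5}/\Gamma_l$. This representation is trivial at $x$, hence near $x$. So $U_{m+5}=\Gamma H_{m+5}$ acts.
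\end{proof}

\section{Comparison of close fields}
Let $P\geq1$ be a power of $p$ and let $N<\infty$. Let $\pi'\in K$ have precision $N$, and let $\pi\in K$ satisfy $|\pi^P-\pi'|\le|\pi'|^N$. Then $\pi$ has precision $N$ as well. Objects attached to $\pi'$ carry a prime. Put $c=\pi^P/\pi'$, which lies in $H'_{N-1}$.

\subsection{The transfer functor}
The map $a\mapsto a^P$ is additive modulo $p$. For $n\le N$ it therefore sends $O_n$ to $O_n'$, bijectively on components. It maps $H_n$ onto $H_n'$ with kernel $\mu_P$; note that $|\xi-1|\le|p|^{1/P}\le|\pi|^N$ for $\xi\in\mu_P$. Hence $U_n'=U_n/\mu_P$.

\begin{lem}\label{lem:theta}
For $1\le n<N$ there is a unique $\theta\colon D_n\to D_n'$ with $\theta(0)=0$ and $t'\circ\theta=t^P$. It satisfies
$$|\theta-T^P|\le r_0',\qquad\theta\circ[a]=[a^P]'\circ\theta,\qquad\theta\circ f=[c]'\circ f'\circ\theta.$$
It identifies $D_n$ with the covering of $D_n'$ obtained by adjoining a $P$-th root of $t'$.
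\end{lem}
\begin{proof}
Put $y=f^j(T)$ and $x_j=c^{-j}y^P$. Then $\pi'^{-j}x_j\to t^P$, and
$$x_{j+1}-f'(x_j)\equiv(c^{-j-1}-c^{-jq})y^{qP}\pmod{py^P}.$$
By \eqref{eq:iterate} we have $|y|\le|\pi|^{j-n}r_0$ and $|y^q|=|f(y)-\pi y|\le|\pi|^{j+1-n}r_0$. So the error is at most $|\pi'|^{N+j-n}r_0'$, and Lemma \ref{lem:shadow}(ii) produces $\theta$. The two identities follow from the uniqueness principle.

The map $(\theta,t)$ sends $D_n$ to the covering in the statement. Both spaces are finite \'etale of degree $q^n$ over $\pi^{-n}D_0$, so it suffices to see that $\theta$ is injective on $\Lambda_n$. Distinct $x,y\in\Lambda_n$ satisfy $|x-y|\ge r_1$. As $|p|<r_1'$, this gives $|x^P-y^P|\ge r_1'>r_0'$.
\end{proof}

In particular $\theta^{-1}(Y_I')=Y_I$. For $M'\in\Mod_m(\pi',A)$ we let $U_m$ act on $\theta^*M'$ through $a\mapsto a^P$, and we put $\varphi(\theta^*v)=\theta^*(c\cdot\varphi'v)$. This defines an exact tensor functor $\theta^*\colon\Mod_m(\pi',A)\to\Mod_m(\pi,A)$. It is compatible with base change and with raising the level.

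\begin{thm}\label{thm:close}
Let $2\le m\le N-7$.
\begin{enumerate}[(i)]
\item The functor $\theta^*$ is fully faithful and multiplies Sen operators by $P$.
\item Every $M\in\Mod_m(\pi,A)$ contains a module of the form $\theta^*M'$ with quotient killed by $t^{P-1}$.
\item There is a natural isomorphism $\RG(M')\simeq\RG(\theta^*M')$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:theta}, for $I\subset[m-1,N-1]$ we have
\begin{equation}\label{eq:graded}
(\theta^*M')_I=\bigoplus_{j=0}^{P-1}t^jM'_I.
\end{equation}
An element $\xi\in\mu_P$ acts on the $j$-th summand by $\xi^j$. On the summand $M_I'$ we have $\nabla=P\nabla'$ and $\varphi=c\varphi'$. Morphisms commute with $\mu_P\subset U_m$, and (i) follows.

For (ii) take $M'=(\theta_*M)^{\mu_P}$. It is a direct summand of $\theta_*M$, hence a vector bundle, and $U_m'=U_m/\mu_P$ acts on it. The Frobenius structure descends, because the square formed by $\theta$, $f$ and $[c]'f'$ is cartesian. For $0<j<P$, multiplication by $t^{P-j}$ maps the $j$-th eigenspace of $\mu_P$ into $M'$.

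For (iii) we use $C_{[m+3,m+4]}$. The group $\mu_P\subset H_N$ acts trivially on its cohomology, so only the summand $j=0$ of \eqref{eq:graded} contributes. This summand is the Herr complex of $M'$ formed with $c\varphi'-1$ and $P\nabla'$. By \eqref{eq:homotopy} we have $c-1=J\nabla'$, so
$$c\varphi'-1=(\varphi'-1)+\varphi'J\nabla'.$$
A triangular change of variables therefore identifies it with the Herr complex formed with $\varphi'-1$ and $\nabla'$. The identification is equivariant for the isomorphism $\Gamma/\Gamma_{m+5}\to\Gamma'/\Gamma'_{m+5}$.
\end{proof}

\subsection{Galois representations}
Now let $\pi,\pi'$ be uniformisers of $L,L'$, and let $A=K$ be finite over $\QQ_p$. We use two known results. By the slope filtration theorem \cite{Ked}, a $(\varphi,\Gamma)$-module over $\cR_K$ is \'etale if and only if it has degree zero and all its saturated $(\varphi,\Gamma)$-submodules have non-negative degree. By \cite{Ber16}, the \'etale $L$-analytic modules are equivalent, as a tensor category, to the $K$-linear $L$-analytic representations of $G_L$.

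\begin{thm}\label{thm:etale}
Let $2\le m\le N-7$. A module $M'\in\Mod_m(\pi',K)$ is \'etale if and only if $\theta^*M'$ is \'etale. In that case the Zariski closures of the images of the two Galois representations are isomorphic over $\overline K$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:levels}, saturated submodules of a module of level $m$ have level $m$. If $\cN\subset\theta^*M'$ is a stable subbundle, then $\cN'=(\theta_*\cN)^{\mu_P}$ is a stable subbundle of $M'$. The inclusion $\theta^*\cN'\subset\cN$ is an inclusion of subbundles of equal rank, hence an equality. So saturated submodules correspond bijectively.

It remains to compare degrees. By taking determinants we may work in rank one. Let $e$ generate a module on $Y_{[m-1,m+1]}$, and write $\varphi e=ge$ on $Y_{[m,m+1]}$. The unit $g$ satisfies $|g|=\lambda|T|^d$ for some $\lambda>0$ and $d\in\ZZ$. Changing $e$ does not change $\lambda$, because $|f(T)|=|T|^q$. Taking for $e$ a generator on the whole half-open annulus shows that the degree is $-\log\lambda$.

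The element $c$ lies in a disc of automorphisms which contains the identity. A unit on a disc has constant absolute value, so $c$ multiplies a generator by a function of absolute value $1$. As $|\theta|=|T|^P$, the functor $\theta^*$ replaces $(\lambda,d)$ by $(\lambda,Pd)$. Hence it preserves degrees.

The resulting tensor functor on representations is fully faithful, and its image is closed under subobjects. The last assertion follows by Tannaka duality.
\end{proof}

\section{Local function fields}
Let $F=\FF_q((z))$ and fix $\zeta\in\Cp^\flat$ with $0<|\zeta|<1$. We embed $F$ into $\Cp^\flat$ by $z\mapsto\zeta$. From now on $K=\Cp$.

\subsection{The category and its cohomology}
Put $\pi_i=(\zeta^{1/p^i})^\sharp$, and let $N_i$ be the largest integer with $|p|\le|\pi_i|^{N_i}$. Then $\pi_{i+1}^p=\pi_i$ and $N_i\to\infty$. Objects attached to $\pi_i$ carry a superscript $(i)$.

\begin{defn}
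The category of \textbf{analytic $(\varphi,\Gamma)$-modules for $F$} is
$$\Mod_F(A)=\varinjlim_{m+7\le N_i}\Mod_m(\pi_i,A).$$
The transition functors are $\theta^*$ and raising the level. The Sen operator of $M\in\Mod_m(\pi_i,A)$, as an object of $\Mod_F(A)$, is induced by $p^{-i}\nabla$.
\end{defn}

The transition functors are fully faithful and preserve $\RG$, by Lemmas \ref{lem:levels} and \ref{lem:stable} and Theorem \ref{thm:close}. So $\RG$ is defined on $\Mod_F(A)$.

\begin{thm}\label{thm:Ffinite}
For $M\in\Mod_F(A)$, the complex $\RG(M)$ lies in $\mathbf D^{[0,2]}_{\mathrm{perf}}(A)$, commutes with affinoid base change, and has Euler characteristic $-\rank M$.
\end{thm}
\begin{proof}
Increase $i$ until $N_i\ge2m+14$. Apply Theorem \ref{thm:perfect} to $M$ and Theorem \ref{thm:euler} to its fibres.
\end{proof}

\subsection{The untilted Carlitz module}
Consider $f_F(T)=\zeta T+T^q$ over $\Cp^\flat$. It defines an action of $o_F$ on the open unit disc, with logarithm $t_F=\lim\zeta^{-j}f_F^j$. We define radii, discs and annuli as before, with $|\zeta|$ in place of $|\pi|$. Then \eqref{eq:iterate} and Lemma \ref{lem:shadow}(i) remain true. Let $\DD_n$ and $\YY_I$ be the perfectoid spaces over $\Cp$ whose tilts are the perfections of these discs and annuli \cite{Sch}. Put $t_i=(t_F^{1/p^i})^\sharp$.

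\begin{lem}\label{lem:iota}
For $1\le n<N_i$ there is a unique map $\iota_i\colon\DD_n\to D_n^{(i)}$ with $\iota_i(0)=0$ and $t\circ\iota_i=t_i$. It is within $r_0^{(i)}$ of $(T^{1/p^i})^\sharp$. It intertwines $f_F$ with $f$, and $\gamma\in o_F^\times$ with $(\gamma^{1/p^i})^\sharp\in U_n^{(i)}$. Moreover $\theta\iota_{i+1}=\iota_i$, and for $I\subset[1,n]$ we have
\begin{equation}\label{eq:roots}
\cO(\YY_I)=\widehat\bigoplus_{\alpha\in\ZZ[1/p]\cap[0,1)}\cO(Y_I^{(i)})\,t_i^\alpha.
\end{equation}
\end{lem}
\begin{proof}
Put $x_j=(f_F^j(T)^{1/p^i})^\sharp$. Since $\sharp$ is multiplicative, and additive modulo $p$, we have $x_{j+1}\equiv f(x_j)$ modulo $px_j$. Also $\pi_i^{-j}x_j\to t_i$. So Lemma \ref{lem:shadow}(ii) gives $\iota_i$, and the uniqueness principle gives the identities.

By tilting, $\DD_n$ is finite \'etale of degree $q^n$ over the perfectoid disc with coordinate $t_i$. As in Lemma \ref{lem:theta}, $\iota_i$ is injective on the fibre over $0$. So $\DD_n$ is the pullback of $D_n^{(i)}$ to that disc, which gives \eqref{eq:roots}.
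\end{proof}

Thus an object of $\Mod_F(\Cp)$ pulls back to a bundle with actions of $\varphi$ and $o_F^\times$. Using $\varphi$, we extend it to all $\YY_I$ with $I\subset[m-1,\infty)$.

We recall the universal cover of the Carlitz module (cf.\ \cite[Section II.2]{FS}). The inverse limit of the open disc along $f_F$ is a perfectoid open disc with coordinate $X$, where
$$\varphi(X)=X^q,\qquad\Big(\sum\gamma_jz^j\Big)(X)=\sum\gamma_jX^{q^j},\qquad|T-X|\le|\zeta|.$$
Its untilt gives torsors $\widetilde\YY_I\to\YY_I$ under the Tate module $\mathcal T\cong o_F$, and $\varphi\circ u=(zu)\circ\varphi$ for $u\in\mathcal T$. The completed Lubin-Tate extension of $F$ is $F_\infty=\FF_q((X^{1/p^\infty}))$. The group $G_F$ acts on it by the formula above, through the Carlitz character $\chi\colon G_F\to o_F^\times$.

Let $\overline F$ be a completed algebraic closure of $F$. On $W(o_{\overline F})[1/p,1/[X]]$ let $|\cdot|_s$ be the Gauss norm with $|[X]|_s=r_s$. For $I=[a,b]$, complete with respect to $\max(|\cdot|_a,|\cdot|_b)$ and apply $\hat\otimes_{\QQ_q}\Cp$. Call the result $B_I$. It carries a continuous $\Cp$-linear action of $G_F$ and isometric isomorphisms $\varphi\colon B_I\to B_{I+1}$. We use the following facts.
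\begin{enumerate}[(a)]
\item The $G_{F_\infty}$-invariants of $B_I$ are $\cO(\widetilde\YY_I)$, with $X^\sharp=[X]$.
\item The kernel of $\varphi-1\colon B_{[a,a+1]}\to B_{a+1}$ is $\Cp$.
\item For $b\in B_I$, the function $\log|b|_s$ is convex in $q^{-s}$.
\end{enumerate}
With coefficients in $\QQ_q$ these are standard \cite{FF,FS}. They extend to $\Cp$ by choosing an orthogonal basis of $\Cp$ over $\QQ_q$. With $X_i=X^{1/p^i}$, Lemma \ref{lem:iota} gives
\begin{equation}\label{eq:teich}
|\iota_i^*T-[X_i]|\le|\pi_i|.
\end{equation}

\begin{lem}\label{lem:trivial}
Let $\mathsf G\in M_d(B_{a+1})$ with $|\mathsf G-1|<1$. Then $\mathsf G\varphi(\mathsf U)=\mathsf U$ for some $\mathsf U\in GL_d(B_{[a,a+1]})$.
\end{lem}
\begin{proof}
Any $b\in B_{a+1}$ is a convergent sum of terms $\lambda[x]$ of norm at most $|b|$, with $\lambda\in\Cp$ and $x\in\overline F$. Solve $y-y^q=x$ with $|y|=\min(|x|,|x|^{1/q})$. Then $|[y]|_{[a,a+1]}\le|[x]|_{a+1}$, and $[y]-[y^q]-[x]\in p[x]W(o_{\overline F})$. Hence there is $g\in B_{[a,a+1]}$ with $|g|\le|b|$ and $|g-\varphi g-b|\le|pb|$.

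Apply this to the entries of $\mathsf G-1$, and put $\epsilon=|\mathsf G-1|$. Then $(1+g)^{-1}\mathsf G\varphi(1+g)$ is within $\epsilon\max(\epsilon,|p|)$ of $1$. Iterating gives $\mathsf U$.
\end{proof}

\subsection{Comparison to Galois representations}
\begin{defn}
For $M\in\Mod_F(\Cp)$ put
$$V(M)=\ker\big(\varphi-1\colon B_{[a,a+1]}\otimes M\to B_{a+1}\otimes M\big).$$
We call $M$ \textbf{\'etale} if $V(M)$ contains a basis of $B_{[a,a+1]}\otimes M$.
\end{defn}

This is independent of $i$ by Lemma \ref{lem:iota}, and of $a$ because $\varphi$ is bijective. If $M$ is \'etale, then by (b) the space $V(M)$ is a continuous representation of $G_F$ of dimension $\rank M$. \'Etale objects are stable under duals and tensor products. They are also stable under extensions: scale the extension class to be small and apply Lemma \ref{lem:trivial}.

\begin{thm}\label{thm:galois}
On \'etale objects $V$ is an exact, fully faithful tensor functor. It induces an injection $\Han^1(M)\to H^1(G_F,V(M))$.
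\end{thm}
\begin{proof}
Exactness and compatibility with tensor products are clear. Using internal Hom, full faithfulness reduces to showing that every $v\in V(M)^{G_F}$ comes from a morphism $\mathbf 1\to M$.

By (a), $v$ is a $\varphi$-invariant section over all $\widetilde\YY_I$ with $I\subset[m-1,\infty)$. Norm $B_I\otimes M$ using a basis of $V(M)$, so that $\varphi$ is an isometry. For $u\in\mathcal T$ put $w=u^*v-v$. Then $w=\varphi^j((z^ju)^*v-v)$. By continuity of the action of $\mathcal T$,
$$|w|_{m+j}=|(z^ju)^*v-v|_m\longrightarrow0\qquad(j\to\infty).$$
Apply (c) on $[m-1,m+j]$ and let $j\to\infty$. This gives $w=0$ on $I=[m,m+1]$. Hence $v\in\cO(\YY_I)\otimes M$.

Write $v=\sum_\alpha v_\alpha t_i^\alpha$ as in \eqref{eq:roots}. Both $\varphi$ and $o_F^\times$ preserve this decomposition, so they fix each term. If $\alpha\in p^{-k}\ZZ$, the corresponding term is a section of the pullback of $M$ to $Y_I^{(i+k)}$. The kernel of $\sharp$ on principal units has $\ZZ_p$-rank one, while $1+z^{m+1}o_F$ has infinite rank. So the image of $o_F^\times$ meets every component of $U_{m+1}^{(i+k)}$ in an infinite set. The term is therefore fixed by all of $U_{m+1}^{(i+k)}$, and in particular by $\mu_{p^k}$. This forces $v_\alpha=0$ for $\alpha\ne0$, and $v_0$ is the required morphism.

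For the last assertion it now suffices to identify $\Han^1(M)$ with $\operatorname{Ext}^1(\mathbf 1,M)$ in $\Mod_F(\Cp)$. The group $H^1(C_{[a,a+1]})$ classifies extensions $M\oplus\cO e$ on $Y_{[a,a+1]}$ with commuting operators $\varphi$ and $\nabla$. The formula $h\cdot e=e+\int_1^h(h'\cdot\nabla e)\,dh'/h'$ shows that these are the same as extensions with $\varphi$ and an action of $H_{a+2}$. By restriction and corestriction, the $\Gamma$-invariant classes are the classes of extensions with an action of $U_{a+2}$. Now pass to the limit over $a$ and $i$.
\end{proof}

Let $a\in U_m^{(i)}$ act on a $\varphi$-invariant basis vector by $a^{p^i}$. This defines an \'etale module of rank one and Sen weight $1$. Its representation is $\chi^\sharp\colon g\mapsto\chi(g)^\sharp$.

\begin{prop}\label{prop:artin}
Every representation of $G_F$ with finite image is of the form $V(M)$.
\end{prop}
\begin{proof}
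Let the representation factor through $\Delta=\operatorname{Gal}(F'/F)$. The $\Delta$-torsor $F'\otimes_FF_\infty$ descends uniquely to $\FF_q((X))$, together with the commuting actions of $o_F^\times$ and of the $q$-Frobenius. Write it as $\FF_q((X))[S]/(g)$, with $g\in\FF_q[[X]][S]$ monic. Let $k$ be the valuation of the discriminant of $g$. All the operators preserve integrality, so they send $S$ into $X^{-k}\FF_q[[X]][S]$. For $n$ large, continuity and Newton's method show that $1+z^no_F$ moves $S$ by $O(X^{q^n-k})$. Taking $p^i$-th roots gives the same data over $\FF_q((X_i))$, with the same $k$.

Lift $g$ and the formulas for the images of $S$ to coefficients in $\ZZ_q[[T]]$ and $T^{-k}\ZZ_q[[T]]$ respectively. On $Y_{[n-1,n]}^{(i)}$ we have $|T|^{-k}\le|\pi_i|^{-\epsilon}$, where $\epsilon\to0$ as $n\to\infty$, independently of $i$. Fix $n$ large, and then fix $i$ with $N_i\ge n+7$. The lift of $g$ defines a finite \'etale covering $Z$ of this annulus.

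By \eqref{eq:digits} and the bound $|T|^{q^n}\le|\pi_i|$, the lifted formulas define commuting actions of $\Delta$, $U_n^{(i)}$ and $\varphi$ on $Z$ up to errors of size at most $|\pi_i|^{1/2}$. Newton's method corrects each formula to an exact root, and its uniqueness statement makes all relations exact. So $\cO(Z)$ is a module of level $n$ with an action of $\Delta$.

By \eqref{eq:teich}, the Teichm\"uller lifts of the $p^i$-th roots of the zeros of $g$ are approximate $B_{[n-1,n]}$-points of $Z$. Newton's method corrects them to exact points, equivariantly for $\varphi$, $G_F$ and $\Delta$. Thus $\cO(Z)$ is \'etale and $V(\cO(Z))$ is the regular representation of $\Delta$. The given representation is a direct summand of a sum of copies of it, so the claim follows from Theorem \ref{thm:galois}.
\end{proof}

\subsection{Weakly admissible implies admissible}
Suppose that $\pi_0=\zeta^\sharp$ is a uniformiser of a finite extension $L/\QQ_p$ with residue field $\FF_q$. Then $\pi_i$ is a uniformiser of $L_i=L(\pi_i)$, and $N_i=p^ie(L/\QQ_p)$.

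By a \emph{filtered $\varphi$-module} we mean a finite dimensional vector space $\cD$ over $\bigcup_iL_i$, with a linear automorphism $\Phi$ and a finite decreasing filtration with jumps in $\ZZ[1/p]$. Let $t_H$ be the sum of the jumps, and let $t_N$ be the $\pi_0$-adic valuation of $\det\Phi$. We call $\cD$ \emph{weakly admissible} if $t_H\le t_N$ on all $\Phi$-stable subspaces, with equality on $\cD$.

For large $i$ the module $\cD$ is defined over $L_i$ and has jumps in $p^{-i}\ZZ$. Let $\cD_i$ be this model, with the jumps multiplied by $p^i$. Define a lattice $M(\cD_i)\subset\cD_i\otimes\cO[1/t]$ by requiring that its completion at each zero of $t$ on $Y_l^{(i)}$ be
$$\sum_jt^{-j}\,\Phi^l(\operatorname{Fil}^j\cD_i)\otimes\widehat\cO.$$
With $\varphi=\Phi\otimes f^*$ this is a module of level $2$. As $\theta$ pulls the logarithm of $\pi_i$ back to the $p$-th power of that of $\pi_{i+1}$, we have $\theta^*M(\cD_i)=M(\cD_{i+1})$. So we obtain a tensor functor $\cD\mapsto M(\cD)\in\Mod_F(\Cp)$.

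The lattice $M(\cD_i)$ is the one of Kisin and Ren, and we use their theorem \cite[Sections 2.2--2.4]{KR} in the following form. Let $\cD_i$ be weakly admissible with jumps in $[-h,h]$, and put $Q=f(T)/T$. Then $M(\cD_i)$ has a basis in which the matrix $\mathsf G$ of $\varphi$ satisfies $Q^h\mathsf G^{\pm1}\in M_d(o_{L_i}[[T]])$.

\begin{thm}\label{thm:CF}
If $\cD$ is weakly admissible, then $M(\cD)$ is \'etale. Writing $V(\cD)=V(M(\cD))$, we have $\Hom_{G_F}(V(\cD),V(\cD'))=\Cp\otimes\Hom(\cD,\cD')$ for weakly admissible $\cD$ and $\cD'$.
\end{thm}
\begin{proof}
The module $\cD_i$ is weakly admissible for the $\pi_i$-adic valuation. Its jumps lie in $[-h,h]$, where $h=p^ih_0$ for a fixed integer $h_0\ge1$. Let $n$ be minimal with $q^{n-2}\ge20h$. Then $n$ grows linearly in $i$, while $N_i$ grows exponentially. So we can fix $i$ with $n+8\le N_i$. Put $\varpi=[X_i]$ and $\eta=|\pi_i|^{-1/20}$. In $B_{[n,n+1]}$ we then have $|\varpi^{-qh}|\le\eta$.

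Let $\overline{\mathsf G}\in GL_d(\FF_q((X_i)))$ be the reduction of $\mathsf G$ modulo $\pi_i$, with $T$ replaced by $X_i$. The matrices $X_i^{(q-1)h}\overline{\mathsf G}{}^{\pm1}$ are integral. By Lang's theorem there is $\overline{\mathsf U}\in GL_d(\overline F)$ with $\overline{\mathsf G}\varphi(\overline{\mathsf U})=\overline{\mathsf U}$. Taking norms in
$$\varphi(\overline{\mathsf U})=\overline{\mathsf G}{}^{-1}\overline{\mathsf U},\qquad\varphi(\overline{\mathsf U}{}^{-1})=\overline{\mathsf U}{}^{-1}\overline{\mathsf G}$$
shows that $X_i^h\overline{\mathsf U}{}^{\pm1}$ are integral.

Let $\mathsf U$ and $\mathsf U'$ be the entrywise Teichm\"uller lifts of $\overline{\mathsf U}$ and $\overline{\mathsf U}{}^{-1}$. The matrices $\mathsf U$, $\mathsf U'$ and $\varphi(\mathsf U)$ have norm at most $\eta$. Moreover $|\mathsf U'\mathsf U-1|\le|\pi_i|\eta^2$, so $\mathsf U$ is invertible over $B_{[n,n+1]}$. By \eqref{eq:teich}, the matrix $\iota_i^*\mathsf G$ is within $|\pi_i|\eta^2$ of $\varpi^{-(q-1)h}(Q^h\mathsf G)(\varpi)$. The latter has entries in $\varpi^{-(q-1)h}(W(o_{\overline F})\otimes_{\ZZ_q}o_{L_i})$ and lifts $\overline{\mathsf G}$. Together these estimates give
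$$|\mathsf U^{-1}(\iota_i^*\mathsf G)\varphi(\mathsf U)-1|\le|\pi_i|\eta^4<1.$$
By Lemma \ref{lem:trivial}, $M(\cD)$ is \'etale.

A section of $M(\cD_i)$ killed by $\nabla$ is a constant vector in $\Cp\otimes\cD$. Hence $\Hom(\mathbf 1,M(\cD))=\Cp\otimes(\cD^{\Phi=1}\cap\operatorname{Fil}^0\cD)$. Apply this to $\cD^\vee\otimes\cD'$ and use Theorem \ref{thm:galois}.
\end{proof}

\begin{rem}
Let $i$ be as in the proof, and consider any affinoid family of $L_i$-analytic $(\varphi,\Gamma)$-modules through $M(\cD_i)$. By Proposition \ref{prop:open} the nearby fibres have level $7$, so they define objects of $\Mod_F(\Cp)$. Their Frobenius matrices are close to that of $M(\cD_i)$, so they are \'etale by Lemma \ref{lem:trivial}. The representations $V(\cD)$ therefore deform inside the analytic category exactly as far as their $p$-adic counterparts do near $M(\cD_i)$.
\end{rem}

\end{document}
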